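\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{MainThm*}{Main Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GLt}{\widetilde{\operatorname{GL}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\ot}{\mathbin{\widetilde{\otimes}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\AF}{\mathcal{A}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PE}{\mathbf{E}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Speh}{\operatorname{Speh}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
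\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Metaplectic tensor products and multiplicity one]{Metaplectic tensor
products and multiplicity one for the discrete spectrum of $\GLt(r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Mt$ be the preimage of a Levi subgroup
$M=\GL_{r_1}\times\cdots\times\GL_{r_k}$ in an arbitrary Kazhdan--Patterson
cover of $\GL_r$ over a number field. We realize the metaplectic tensor product
of automorphic representations as a canonical irreducible space of automorphic
forms on $\Mt$. We then show that these products exhaust the discrete spectrum
of $\Mt$, that each occurs exactly once, and that each is determined by almost
all of its local components. In particular, multiplicity one and strong
multiplicity one hold for $\GLt_r$, with no condition on the cover or on the
local components. Along the way we show that the residual spectrum of $\GLt_r$
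consists of Speh representations. The proofs use Eisenstein series, and need
neither the trace formula nor Whittaker models.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a number field containing the group $\mu_n$ of all $n^{\rm th}$ roots
of unity, and let $\GLt_r$ be the $n$-fold cover of $\GL_r(\A)$ with twisting
parameter $c$ defined by Kazhdan and Patterson \cite{KP}. Let $\Mt$ be the
preimage of $M(\A)$, where
\[
M=\GL_{r_1}\times\cdots\times\GL_{r_k}\subseteq\GL_r .
\]
The blocks $\GLt_{r_i}$ do not commute in $\Mt$, so the ordinary tensor product
of representations $\pi_i$ of the blocks is not a representation of $\Mt$.

Over a local field a substitute was found by Kable \cite{Kable} and Mezo
\cite{Mezo}, and it was made into a functor by Kaplan, Lapid and Zou \cite{KLZ}.
It depends on a character $\omega$ of the center of $\GLt_r$. The main theorem
of Takeda \cite{T1} says that, for unitary automorphic subrepresentations
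$\pi_i$ and under a technical hypothesis, the restricted product of the local
metaplectic tensor products is automorphic, and is cuspidal or square-integrable
if all the $\pi_i$ are. Takeda later removed the technical assumptions
\cite{T2}. In both constructions one chooses an irreducible constituent of a
space which might be reducible. As is pointed out in \cite[\S5]{T1}, what is
missing is a multiplicity one theorem for $\Mt$.

In this paper we prove that theorem, and determine the whole discrete spectrum
$\AF_2(\Mt)$. Let $X$ be the group of Hecke characters $\chi$ with $\chi^n=1$.
It acts on representations by twisting. We call an automorphic character
$\omega$ of the center of $\GLt_r$ \emph{compatible} with $\pi_1,\dots,\pi_k$ if,
over the scalars $a^nI_r$, it is the product of their central characters.

\begin{MainThm*}
Let $n$, $c$ and $M$ be arbitrary.
\begin{enumerate}[(a)]
\item To irreducible automorphic subrepresentations $\pi_i$ of $\GLt_{r_i}$ and
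a compatible $\omega$ there is attached a canonical irreducible space
$(\pi_1\ot\cdots\ot\pi_k)_\omega$ of automorphic forms on $\Mt$, whose local
components are Mezo's metaplectic tensor products. It is cuspidal (resp.\
square-integrable modulo center) if and only if all the $\pi_i$ are.
\item We have
\[
\AF_2(\Mt)=\bigoplus_{\pi_1,\dots,\pi_k}\ \bigoplus_\omega\
(\pi_1\ot\cdots\ot\pi_k)_\omega ,
\]
where $\pi_i$ runs over the irreducible subrepresentations of
$\AF_2(\GLt_{r_i})$ modulo $X$, and $\omega$ over the compatible characters.
\item Two irreducible subrepresentations of $\AF_2(\Mt)$ whose local components
are equivalent at almost all places are equal as spaces of functions.
\end{enumerate}
\end{MainThm*}

For $k=1$, part (c) is multiplicity one and strong multiplicity one for the
discrete spectrum of $\GLt_r$. To our knowledge this was available only in
special cases, through the trace formula. Flicker \cite{F} treated $r=2$,
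Flicker and Kazhdan \cite{FK} treated cuspidal representations subject to local
conditions, and Mezo \cite{Mezo2} obtained a global correspondence with $\GL_r$
under an assumption on $n$. Multiplicity one for covers of split tori is due to
Weissman \cite{We}. The classical proof for $\GL_r$ does not apply to covers,
because Whittaker models are not unique.

To reach the non-cuspidal part of the spectrum we prove the analogue of the
theorem of M{\oe}glin and Waldspurger \cite{MW89}. Put $\nu=|\det|^{1/n}$. For a
unitary cuspidal representation $\tau$ of $\GLt_m$ and a large finite set $S$ of
places, we will see that $L^S(s,\tau\times\tau^\vee)$ has a rightmost real pole
$\sigma(\tau)\geq1/m$.

\medskip
\noindent{\bf Theorem \ref{T:speh}.} {\it The irreducible subrepresentations of
$\AF_2(\GLt_r)$ are parametrized by the triples $(\tau,a,\omega)$, where $r=am$,
$\tau$ is a unitary cuspidal representation of $\GLt_m$ taken modulo $X$, and
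$\omega$ is compatible with $a$ copies of $\tau$. The representation
$\Speh(\tau,a)_\omega$ attached to such a triple is the full space of residues
of the Eisenstein series induced from
$(\tau\ot\cdots\ot\tau)_\omega\nu^\lambda$ at
$\lambda=\sigma(\tau)(\frac{a-1}2,\frac{a-3}2,\dots,\frac{1-a}2)$.}
\medskip

For $m=1$ these are the theta representations of \cite{KP}. For larger $m$,
residues of this kind were constructed by Suzuki \cite{Su}, and on other covers
by Kaplan \cite{Ka}, under assumptions of the type that a Shimura correspondence
would supply. We make no such assumption. On the other hand, we do not compute
$\sigma(\tau)$. It is $1$ if $m=1$, and it is $2$ for the cuspidal theta
representations of the double cover of $\GL_2$. We expect it to be always an
integer, but we neither prove nor use this.

Let us explain the idea in the cuspidal case. Suppose that $\tau$ and $\tau'$ are
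orthogonal spaces of cusp forms on $\GLt_m$ with the same central character and
Satake parameters. The intertwining operator on $\GLt_{2m}$ carries functions
induced from $\tau\ot\tau'$ to functions induced from the orthogonal space
$\tau'\ot\tau$. By the Maass--Selberg relation it then has no pole in $\Re s>0$.
But its unramified part is
$L^S(s,\tau\times\tau^\vee)/L^S(s+1,\tau\times\tau^\vee)$, which has such a pole
by Landau's lemma. For this argument the metaplectic tensor product has to be a
definite space of functions, and not only an equivalence class. This is why we
begin with a new construction of it in Section \ref{S:mtp}.

Several ingredients are borrowed. The continuation of partial $L$-functions by
constant terms is Langlands' method, extended to covers by Gao \cite{Gao}. The
lower bound for a Rankin--Selberg coefficient in Lemma \ref{L:landau} appears in
Brumley \cite{Br}. Lemma \ref{L:standard} is a form of Langlands' combinatorial
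lemma, close in spirit to the use of leading exponents in \cite{BL}, and Lemma
\ref{L:residue} follows Langlands' computation of volumes \cite{La}. The roles of
segments and of $\sigma(\tau)$ parallel those of segments and of the
reducibility point in the local classification of \cite{KLZ}.

\medskip
\begin{center}{\bf Notations}\end{center}

A group with a tilde is a cover of the adelic points. We regard $\GL_r(F)$ and
the adelic unipotent groups as subgroups of $\GLt_r$ through their canonical
splittings. We fix $\mu_n\subset\C^\times$, and all forms and representations
are genuine. The global $n^{\rm th}$ order Hilbert symbol is $(-,-)$. Levi and
parabolic subgroups are standard, and $K$ is the preimage of the standard
maximal compact subgroup.

We write $\AF(\Mt)$ for the space of $K$-finite automorphic forms. (One passes
to the smooth forms of \cite{T1} by completion.) A \emph{representation} in
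$\AF(\Mt)$ always means a submodule, that is, an actual space of functions. Let
$A_M\cong\R_{>0}^k$ be the usual connected subgroup of the archimedean center.
It lifts uniquely to a central subgroup of $\Mt$. Then $\AF_2(\Mt)$ is the span
of the forms on which $A_M$ acts by a unitary character and which are
square-integrable on $A_MM(F)\backslash\Mt$. It is semisimple, and we call its
irreducible submodules \emph{discrete}. A representation is \emph{normalized} if
$A_M$ acts trivially. For $\chi\in X^k$ and $\lambda\in\C^k$ we have the
characters $\prod_i\chi_i(\det g_i)$ and $\prod_i\nu(g_i)^{\lambda_i}$ of $\Mt$,
denoted by $\chi$ and $\nu^\lambda$. We put $X^kV=\sum_{\chi\in X^k}\chi V$.

\section{\bf The metaplectic cover $\Mt$ and its Eisenstein series}

In this section we collect the known results that will be used.

\subsection{\bf The structure of $\Mt$}

The following facts are in \cite[\S\S2--3]{T1}. There are embeddings
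$\iota_i:\GLt_{r_i}\to\Mt$ over the blocks which respect $\mu_n$ and the rational
points, and
\begin{equation}\label{E:blocks}
[\iota_i(g),\iota_j(h)]=(\det g,\det h)^{1+2c}\qquad(i\neq j).
\end{equation}
If $g,z\in\Mt$ lie over $\diag(g_1,\dots,g_k)$ and
$\diag(z_1I_{r_1},\dots,z_kI_{r_k})$, then
\begin{equation}\label{E:scalars}
[g,z]=\prod_i\Big(\det g_i,\ z_i^{-1}\prod_jz_j^{(1+2c)r_j}\Big).
\end{equation}
Put $N=(1+2c)r-1$ and $d=\gcd(n,N)$. The center $Z=Z_r$ of $\GLt_r$ is the
preimage of $\A^{\times n/d}I_r$. We let $Z^{(n)}$ be the preimage of
$\A^{\times n}I_r$.

The group $D=\A^\times/\A^{\times n}$ is locally compact and totally
disconnected. The image $\Gamma$ of $F^\times$ in $D$ is cocompact, and it is
discrete by \cite[Appendix A]{T1}. The dual of $D/\Gamma$ is $X$. By Kummer
theory and class field theory, $y\mapsto(-,y)$ is an isomorphism
$F^\times/F^{\times n}\to X$.

Let $\Mt_v^{(n)}$ be the subgroup of the local cover $\Mt_v$ where each block has
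determinant in $F_v^{\times n}$. The blocks commute there, so it acts on
$\pi_{1,v}\otimes\cdots\otimes\pi_{k,v}$. Mezo's product is the unique
irreducible representation of $\Mt_v$ on which $Z_v$ acts by $\omega_v$ and whose
restriction to $\Mt_v^{(n)}$ has a constituent in common with this tensor
product. (See \cite{Mezo} and \cite[\S\S4.1--4.2]{T1}.)

\subsection{\bf Satake parameters}\label{S:satake}

Let $\pi$ be an irreducible representation in $\AF(\GLt_r)$. For almost all $v$,
$\pi_v$ is the spherical constituent of an unramified principal series. The
standard lifts of the $r$ elements $\diag(1,\dots,\varpi_v^n,\dots,1)$ are
central in the covering torus. Their eigenvalues on the inducing representation
define a semisimple class $t_v(\pi)$ in $\GL_r(\C)$. For $\Mt$ one gets a class
in $M(\C)$ in the same way. These classes are compatible with normalized
parabolic induction, and for almost all $v$
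\[
t_v(\chi\pi)=t_v(\pi)\quad(\chi\in X),\qquad t_v(\pi\nu^s)=q_v^{-s}t_v(\pi).
\]
Since the above elements lie in $\Mt_v^{(n)}$, the class of a metaplectic tensor
product is $(t_v(\pi_1),\dots,t_v(\pi_k))$. If $\pi$ is unitary, then
$t_v(\pi)^{-1}$ is conjugate to $\overline{t_v(\pi)}$, and the eigenvalues are
bounded by $q_v^{C_0}$ with $C_0$ depending only on $n$ and $r$. The value of the
central character at the standard lift of $\varpi_v^nI_r$ is $\det t_v(\pi)$.
Hence almost all the $t_v(\pi)$ determine the central character on $Z^{(n)}$.

For $\pi$ on $\GLt_r$ and $\pi'$ on $\GLt_{r'}$, a large finite set $S$, and
$\Re s\gg0$, put
\begin{align*}
L^S(s,\pi\times\pi'^\vee)&=\prod_{v\notin S}
\det\big(1-q_v^{-s}\,t_v(\pi)\otimes t_v(\pi')^{-1}\big)^{-1},\\
C^S(s,\pi,\pi')&=L^S(s,\pi\times\pi'^\vee)/L^S(s+1,\pi\times\pi'^\vee).
\end{align*}

\subsection{\bf Eisenstein series}

Our reference is \cite{MW}, which is written for finite central covers. Let
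$P=MU$ be a parabolic subgroup of a Levi subgroup $L$, and let $\Sigma$ be a
representation in $\AF(\Mt)$. We let $I^L(\Sigma)$ be the space of $K$-finite
functions $\phi$ on $U(\A)M(F)\backslash\Lt$ such that
$g\mapsto\delta_P(g)^{-1/2}\phi(gh)$ lies in $\Sigma$ for each $h\in K\cap\Lt$.
We drop $L$ if it is the full group. Restriction to $K$ identifies
$I^L(\Sigma\nu^\lambda)$ with $I^L(\Sigma)$. Inner products of such functions are
integrals over $(A_MM(F)\backslash\Mt)\times(K\cap\Lt)$.

We write $E(\phi,\lambda)$ for the Eisenstein series, $f_P$ for the constant term
of $f$, and $J(w,\lambda)$ for the intertwining operator given by
$\int\phi_\lambda(w^{-1}ug)\,du$. Put ${}^wf(g)=f(w^{-1}gw)$. For discrete
$\Sigma$ the integral shows that
\begin{equation}\label{E:space}
J(w,\lambda)I^L(\Sigma)\subseteq I^L({}^w\Sigma)
\end{equation}
as spaces of functions. Indeed, as a function of the Levi variable, the
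integrand lies in the closure of ${}^w\Sigma$ after a change of variables in $u$.

\smallskip
\noindent{\bf (E1)} (\cite[I.3, I.4.11, III.2]{MW}.) An automorphic form is
determined by its \emph{cuspidal components}, the cuspidal projections of its
constant terms. The irreducible cuspidal representations of Levi subgroups
occurring in them, after normalization by $\delta_P^{-1/2}$, form its
\emph{cuspidal support}. For the forms in an irreducible representation these are
all conjugate under the Weyl group. A form with unitary $A_L$-character is
square-integrable if and only if the real parts of their exponents are
combinations of the simple roots with strictly negative coefficients.

\smallskip
\noindent{\bf (E2)} (\cite[II.1.7, IV.1, VI.2]{MW}.) For discrete $\Sigma$, both
$E(\phi,\lambda)$ and $J(w,\lambda)$ are meromorphic in $\lambda$. Leading Laurent
coefficients of $E$ are automorphic forms, whose constant terms are the
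corresponding coefficients of the constant terms of $E$. For cuspidal $\Sigma$,
the singularities of $E$ are those of its cuspidal components, and $J(w,\lambda)$
is a product of rank one operators, one for each inversion of $w$.

Suppose that $M=\GL_m\times\cdots\times\GL_m$, that $Q\supseteq P$, and that
$\phi$ is induced from $Q$ and has cuspidal components only along $P$. Then the
only cuspidal component of $E(\phi,\lambda)$ is
\begin{equation}\label{E:constant}
E(\phi,\lambda)_P=\sum_wJ(w)(\phi_\lambda)_P ,
\end{equation}
where $w$ runs over the permutations of the blocks of $M$, inside the ambient
group, which are increasing on each block of $Q$. This is the usual computation
with the Bruhat decomposition (see also \cite{BL}).

\smallskip
\noindent{\bf (E3)} (\cite[IV.2--IV.3]{MW}.) Let $P$ be maximal in $L$, let
$\Sigma$ be normalized and cuspidal, and let $s=x+iy$ be the difference of the
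two relevant coordinates of $\lambda$. The squared norm of the truncated
Eisenstein series is a positive multiple of
\begin{equation}\label{E:MS}
\frac{e^{2xT}\|\phi\|^2-e^{-2xT}\|J(s)\phi\|^2}{2x}
+\frac{\Im\big(e^{2iyT}\la\phi,J(s)\phi\ra\big)}{y},
\end{equation}
where $T$ is the suitably scaled truncation parameter. The second term is absent
if the two blocks have different sizes. Since \eqref{E:MS} is non-negative, the
poles of $J(s)$ in $x>0$ are real and simple, and $J(s)$ is bounded for
$|y|\geq1$ in vertical strips there.

\smallskip
\noindent{\bf (E4)} (\cite[II.1--II.2, III.2]{MW}.) Fix $L$ and a unitary
$\omega$. Consider the irreducible cuspidal $\Sigma$ on Levi subgroups of $\Lt$
on which $A_L$ acts trivially and $Z$ acts by $\omega$. They form a complex
manifold whose components are affine spaces $\{\Sigma\nu^\lambda\}$. For
$\Sigma_0$ unitary and $\lambda$ real put
$(\Sigma_0\nu^\lambda)^*=\Sigma_0\nu^{-\lambda}$. Let $\Phi$ be an entire section
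of the family $I^L(\Sigma)$, supported on finitely many components, with values in
a finite dimensional space and rapidly decreasing in vertical strips. It defines
a pseudo-Eisenstein series $\PE_\Phi$. These series are dense in
$L^2(A_LL(F)\backslash\Lt,\omega)$, and non-conjugate components give orthogonal
subspaces. On the component of a normalized $\Sigma$ with ${}^w\Sigma=\Sigma$ for
all block permutations $w$ in $L$,
\begin{equation}\label{E:inner}
\la\PE_\Phi,\PE_{\Phi'}\ra=\int_{\Re\lambda\gg0}\sum_w
\la J(w,\lambda)\Phi(\lambda),\Phi'(-w\bar\lambda)\ra\,d\lambda .
\end{equation}

For $\psi\in\AF_2(\Lt)$, the number $\la\psi,\PE_\Phi\ra$ depends only on jets of
bounded order of $\Phi$ at the points $\Sigma^*$, for $\Sigma$ in the cuspidal
support of $\psi$. If the only cuspidal component of $\psi$ is
$\psi_P\in I^L(\Sigma)$, it equals $\la\psi_P,\Phi(\Sigma^*)\ra$. Finally, let $h$
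be a Weyl invariant entire function which is supported on finitely many
components and bounded in vertical strips. Then $\PE_\Phi\mapsto\PE_{h\Phi}$
extends to a bounded operator $\Op(h)$, whose adjoint is $\Op(h^*)$ with
$h^*(\Sigma)=\overline{h(\Sigma^*)}$. In particular $\Op(h)$ is normal.

\section{\bf The global metaplectic tensor product}\label{S:mtp}

\subsection{\bf The construction}

Let $M'=\GLt_{r_1}\times\cdots\times\GLt_{r_k}$ be the direct product. By
Harish-Chandra's finiteness theorem, the space of automorphic forms on $M'$ that
are genuine in each variable is $\AF(M')=\bigotimes_i\AF(\GLt_{r_i})$. Define a
surjection $j:M'\to\Mt$ by $j(g)=\iota_1(g_1)\cdots\iota_k(g_k)$. By
\eqref{E:blocks},
\[
j(g)j(h)=b(g,h)j(gh),\qquad b(g,h)=\prod_{i>l}(\det g_i,\det h_l)^{1+2c}.
\]
We view functions on $D^k$ as functions on $M'$ through the determinants. Thus
$b$ is a locally constant bicharacter of $D^k$, and it is trivial on
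$\Gamma^k\times\Gamma^k$.

By a \emph{theta factor} we mean a locally constant function $\theta$ on $D^k$
such that
\[
|\theta|=1,\qquad\theta(\gamma x)=b(\gamma,x)^{-1}\theta(x)\quad
(\gamma\in\Gamma^k).
\]
Theta factors exist. Indeed, take a compact open subgroup which meets $\Gamma^k$
trivially. Finitely many of its cosets form a fundamental domain $\Omega$ for
$\Gamma^k$, and we may put $\theta(\gamma x)=b(\gamma,x)^{-1}$ for $x\in\Omega$.
Given $\theta$, we attach to $\varphi\in\AF(M')$ the genuine function
$\Theta\varphi$ on $\Mt$ defined by
\[
\Theta\varphi(j(g))=\theta(g)\varphi(g).
\]
We call a representation in $\AF(M')$ or $\AF(\Mt)$ \emph{saturated} if it is
stable under multiplication by $X^k$. It is then stable under multiplication by
every locally constant function on the compact group $(D/\Gamma)^k$.

\begin{Prop}\label{P:theta}
The map $\Theta$ is a linear bijection $\AF(M')\to\AF(\Mt)$. It preserves
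absolute values and inner products, and it commutes with constant terms and with
the action of each $\Mt_v^{(n)}$. It induces a bijection between the saturated
representations on the two sides, which does not depend on $\theta$.
\end{Prop}

\begin{proof}
For $\gamma\in M(F)$ we have
\[
\Theta\varphi(j(\gamma)j(g))=b(\gamma,g)\theta(\gamma g)\varphi(\gamma g)
=\theta(g)\varphi(\gamma g).
\]
So left invariance under $M(F)$ is preserved in both directions. For right
translation by $h\in M'$ we find
\begin{equation}\label{E:translate}
j(h)\cdot\Theta\varphi=\Theta\big(u_h\,(h\cdot\varphi)\big),\qquad
u_h(g)=b(g,h)\theta(gh)/\theta(g).
\end{equation}
Since $b$ is a bicharacter, $u_h(\gamma g)=u_h(g)$. So $(h,g)\mapsto u_h(g)$ is
a locally constant function on $D^k\times(D/\Gamma)^k$. By compactness, $u_h=1$
for all $h$ in an open subgroup of $D^k$. Hence $\Theta$ commutes with the Lie
algebra, with each $\Mt_v^{(n)}$, and with an open subgroup of finite index in
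$K$. As $|\theta|=1$ and $\theta$ is invariant under unipotent elements, the
first two assertions follow. By \eqref{E:translate}, both $\Theta$ and
$\Theta^{-1}$ preserve saturated representations. Finally, the quotient of two
theta factors is a locally constant function on $(D/\Gamma)^k$.
\end{proof}

The next lemma allows us to cut a saturated representation into irreducible ones
by means of the center alone.

\begin{Lem}\label{L:twist}
\begin{enumerate}[(a)]
\item If $\chi\in X^k$ is trivial on $Z$, then $\chi V=V$ for every
representation $V$ in $\AF(\Mt)$. The same holds for $M'$, with $\prod_iZ_{r_i}$
in place of $Z$.
\item Two automorphic characters of $Z$ which agree on $Z^{(n)}$ differ by
$\eta\circ\det$ for some $\eta\in X$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Write $\chi_i=(-,y_i)$ with $y_i\in F^\times$, and put
$y=\prod_iy_i^{r_i}$. The assumption says that $y^{n/d}\in F^{\times n}$. Since
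$\mu_n\subset F$, this gives $y\in F^{\times d}$. So $y\equiv u^N$ modulo
$F^{\times n}$ for some $u\in F^\times$. Put $z_i=y_i^{-1}u^{1+2c}$. Then
\[
z_i^{-1}\prod_lz_l^{(1+2c)r_l}=y_i\,(y^{-1}u^N)^{1+2c}\equiv y_i .
\]
By \eqref{E:scalars}, the element $z=\diag(z_iI_{r_i})\in M(F)$ satisfies
$[g,z]=\chi(g)$. Hence for every automorphic form $f$,
\[
f(gz)=\chi(g)f(zg)=\chi(g)f(g).
\]
Right translation by $z$ preserves $V$. Indeed, its archimedean part is an element
of $K$ times the exponential of a central element of the Lie algebra, and the
latter acts locally finitely. For $M'$, apply the case $k=1$ to each factor.

(b) The quotient of the two characters is a character of the compact group
$\A^{\times n/d}/(F^\times\cap\A^{\times n/d})\A^{\times n}$, which embeds in
$D/\Gamma$. Extend it to $\eta_0\in X$ and put $\eta=\eta_0^{1+2c}$. For
$a\in\A^{\times n/d}$ we get $\eta(a^r)=\eta_0(a^{N+1})=\eta_0(a)$.
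\end{proof}

For irreducible representations $\pi_i$ in $\AF(\GLt_{r_i})$ put
\[
W(\pi_1,\dots,\pi_k)=\Theta(X\pi_1\otimes\cdots\otimes X\pi_k).
\]
We define $(\pi_1\ot\cdots\ot\pi_k)_\omega$ to be the subspace on which $Z$ acts
by $\omega$.

\begin{Thm}\label{T:mtp}
We have $W(\pi_1,\dots,\pi_k)=\bigoplus_\omega(\pi_1\ot\cdots\ot\pi_k)_\omega$,
where $\omega$ runs over the compatible characters. Each summand has the
properties stated in part (a) of the Main Theorem.
\end{Thm}

\begin{proof}
By Lemma \ref{L:twist}(a), $\bigotimes_iX\pi_i$ is a direct sum of irreducible
representations with distinct central characters, which $X^k$ permutes
transitively. So it is a minimal non-zero saturated representation, and therefore
so is $W=W(\pi_1,\dots,\pi_k)$.

The group $Z^{(n)}$ acts on $W$ by the product of the central characters, and
$Z\cap M(F)$ acts trivially. The quotient of $Z$ by the product of these two
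groups is profinite. As the action is smooth, $W$ is the direct sum of its
eigenspaces $W_\omega$ with $\omega$ compatible. By Lemma \ref{L:twist}(b) these
are twists of one another, so all of them are non-zero.

Let $V\subseteq W_\omega$ be a non-zero subrepresentation. By minimality
$W=X^kV$. Hence $W_\omega$ is the sum of the $\chi V$ with $\chi|_Z=1$, and this
sum is $V$ by Lemma \ref{L:twist}(a). So $W_\omega$ is irreducible.

As a representation of $\Mt_v^{(n)}$, the space $W$ is a sum of copies of
$\bigotimes_i\pi_{i,v}$. This identifies the local components of $W_\omega$ with
Mezo's products. The assertions on cuspidality and square-integrability follow
from Proposition \ref{P:theta}, since $W=X^kW_\omega$.
\end{proof}

\subsection{\bf Twists by Weyl group elements}

The following is proved up to equivalence in \cite{T1}. We need it as an equality
of spaces.

\begin{Prop}\label{P:weyl}
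Let $w$ be the permutation matrix which rearranges the blocks of $M$ in the order
$i_1,\dots,i_k$. Then
\[
{}^w(\pi_1\ot\cdots\ot\pi_k)_\omega=(\pi_{i_1}\ot\cdots\ot\pi_{i_k})_\omega .
\]
In particular, let $\pi,\pi'$ be normalized discrete representations of $\GLt_m$
with $\pi'\perp X\pi$, and let $w$ interchange the two blocks of
$\GL_m\times\GL_m$. Then $(\pi\ot\pi')_\omega$ is orthogonal to its twist by $w$.
\end{Prop}

\begin{proof}
The conjugate of $\iota_i$ by $w$ and the corresponding embedding for $wMw^{-1}$
cover the same map. So they differ by a continuous homomorphism
$\GL_{r_i}(\A)\to\mu_n$, which factors through $D$. By \eqref{E:blocks},
reordering the factors of $j$ only introduces Hilbert symbols of determinants.
Let $\Theta'$ be defined by a theta factor for $wMw^{-1}$, and let $\varphi^w$ be
$\varphi$ with its variables permuted. Then
${}^w(\Theta\varphi)=\Theta'(u\varphi^w)$ for a locally constant function $u$ of
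absolute value one on $D^k$, which is independent of $\varphi$.

Both $\varphi^w$ and $u\varphi^w$ are invariant under the rational points, and
the forms $\varphi$ have no common zero. So $u$ is $\Gamma^k$-invariant. Hence $w$
carries $W(\pi_1,\dots,\pi_k)$ onto $W(\pi_{i_1},\dots,\pi_{i_k})$. As $w$
centralizes $Z$, the first assertion follows. The second holds because $\Theta$
preserves inner products and $X\pi\otimes X\pi'\perp X\pi'\otimes X\pi$.
\end{proof}

We also note a consequence of Lemma \ref{L:twist}(a). If $\pi$ and $\pi'$ are
normalized discrete representations of $\GLt_m$ with the same central character,
then
\begin{equation}\label{E:perp}
\pi'\perp\pi\quad\Longrightarrow\quad\pi'\perp X\pi .
\end{equation}
Indeed, each $\chi\pi$ either equals $\pi$ or has a different central character.

\section{\bf Multiplicity one for cusp forms}

Let $\pi$ and $\pi'$ be discrete representations of $\GLt_m$ and $\GLt_{m'}$, and
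let $\Pi=(\pi\ot\pi')_\omega$ for some compatible $\omega$. We write $J(s)$ for
the operator on $I(\Pi\nu^\lambda)$ which interchanges the two blocks, where
$s=\lambda_1-\lambda_2$.

\begin{Lem}\label{L:pole}
Let $S$ be sufficiently large. Then $C^S(s,\pi,\pi')$ is meromorphic on $\C$, and
each of its poles is a pole of $J(s)\phi$ for some $\phi\in I(\Pi)$.
\end{Lem}

\begin{proof}
Let $\phi=\otimes_v\phi_v$ be spherical outside $S$. With suitable local
measures, the Gindikin--Karpelevich formula \cite[Proposition I.2.4]{KP} gives
\[
J(s)\phi=C^S(s,\pi,\pi')\cdot\bigotimes_{v\in S}J_v(s)\phi_v\otimes\phi'^S
\]
for $\Re s\gg0$, where $\phi'^S$ is a fixed non-zero spherical vector. Each
$J_v(s)$ is meromorphic (\cite[\S2]{Li}). At an archimedean place it is a
meromorphic family of continuous operators on the smooth vectors
(\cite[10.1]{Wa}). So it suffices to show that $J_v(s)$ does not vanish at any
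point $s_0$.

Take a section supported in the open Bruhat cell, given on the unipotent group by
$u\mapsto\beta(u)\xi$. Here $\xi\neq0$ is a vector of $\Pi_v$, and $\beta$ is
smooth and compactly supported with integral $1$. This section is entire in $s$,
and its intertwining integral at the identity is $\xi$. Hence the leading Laurent
coefficient of $J_v(s)$ at $s_0$ occurs in degree at most $0$. By density, this
coefficient is non-zero on some $K_v$-finite vector.
\end{proof}

\begin{Prop}\label{P:holomorphic}
Let $\tau$ and $\tau'$ be irreducible normalized cuspidal representations of
$\GLt_m$ and $\GLt_{m'}$. Assume that $m\neq m'$, or that $\tau'\perp X\tau$. Then
$C^S(s,\tau,\tau')$ is holomorphic in $\Re s>0$ for all sufficiently large $S$.
\end{Prop}

\begin{proof}
The second term of \eqref{E:MS} is absent if $m\neq m'$. Otherwise it vanishes by
\eqref{E:space} and Proposition \ref{P:weyl}. Therefore
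$\|J(s)\phi\|\leq e^{2xT}\|\phi\|$ at all regular points with $x>0$ and $y\neq0$.
So $J(s)\phi$ has no pole in $\Re s>0$, and we apply Lemma \ref{L:pole}.
\end{proof}

\begin{Lem}\label{L:landau}
Let $\tau$ be an irreducible unitary cuspidal representation of $\GLt_m$. There
is a real number $\sigma(\tau)\geq1/m$ with the following property. For all
sufficiently large $S$, the function $C^S(s,\tau,\tau)$ has a pole at
$\sigma(\tau)$, and it is finite and positive for real $s>\sigma(\tau)$.
\end{Lem}

\begin{proof}
Write $L^S(s)=L^S(s,\tau\times\tau^\vee)$. By unitarity and Cauchy's identity,
\[
L^S(s)=\prod_{v\notin S}\sum_\alpha|s_\alpha(t_v(\tau))|^2q_v^{-|\alpha|s},
\]
where $\alpha$ runs over the partitions with at most $m$ parts and $s_\alpha$ is
the Schur polynomial. This Dirichlet series has non-negative coefficients. The
partition $(1,\dots,1)$ of $m$ contributes
$|\det t_v(\tau)|^2q_v^{-ms}=q_v^{-ms}$. So the abscissa of convergence
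$\sigma_S$ is at least $1/m$, and it is finite.

By Lemma \ref{L:pole} and the relation $L^S(s)=C^S(s,\tau,\tau)L^S(s+1)$, the
function $L^S$ is meromorphic on $\C$. By Landau's lemma it has a pole at
$\sigma_S$. It is finite and positive on $(\sigma_S,\infty)$, so
$C^S(s,\tau,\tau)$ has the stated properties with respect to $\sigma_S$.

If $S'\supseteq S$, then $L^{S'}$ is $L^S$ times an entire function. So
$\sigma_{S'}$ is one of the finitely many poles of $L^S$ in $[1/m,\sigma_S]$. As
$\sigma_{S'}$ is non-increasing in $S'$, it is eventually constant.
\end{proof}

\begin{Thm}\label{T:cuspidal}
Let $\tau$ and $\tau'$ be irreducible cuspidal representations in $\AF(\GLt_m)$
with $t_v(\tau)=t_v(\tau')$ for almost all $v$. Then $\tau'=\chi\tau$ for some
$\chi\in X$. If the central characters agree, then $\tau'=\tau$.
\end{Thm}

\begin{proof}
The central characters agree on $Z^{(n)}$. After twisting both representations by
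the same power of $\nu$, we may assume that they are normalized. After twisting
$\tau'$ as in Lemma \ref{L:twist}(b), we may assume that the central characters
are equal.

Suppose that $\tau'\neq\tau$. The orthogonal complement of $\tau$ in
$\tau\oplus\tau'$ is equivalent to $\tau'$, so we may assume $\tau'\perp\tau$. By
\eqref{E:perp} and Proposition \ref{P:holomorphic}, the function
$C^S(s,\tau,\tau')=C^S(s,\tau,\tau)$ is holomorphic in $\Re s>0$ for large $S$.
This contradicts Lemma \ref{L:landau}.
\end{proof}

\section{\bf The discrete spectrum}

\subsection{\bf Cuspidal exponents as words}

A \emph{letter} of degree $m$ is an $X$-orbit of irreducible cuspidal
representations of $\GLt_m$. Each letter is uniquely of the form $\tau\nu^e$,
where $\tau$ is a unitary letter and $e\in\R$. We call $e$ its \emph{exponent}
and $\tau\nu^\R$ its \emph{line}. A \emph{word} is a finite sequence
$y=\rho_1\cdots\rho_k$ of letters. Its degree is the sum of their degrees. Its
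\emph{center} $e(y)$ is the mean of their exponents, weighted by the degrees. A
\emph{segment} is a word of the form
\[
(\tau\nu^e)(\tau\nu^{e+\sigma})\cdots(\tau\nu^{e+(a-1)\sigma}),\qquad
\sigma=\sigma(\tau),\quad a\geq1 .
\]

By Theorem \ref{T:cuspidal} and Proposition \ref{P:theta}, the space of cusp
forms on $\Mt$ is
\[
\bigoplus_{\rho_1\cdots\rho_k}
\C[\log\nu(g_1),\dots,\log\nu(g_k)]\cdot W(\rho_1,\dots,\rho_k),
\]
the sum being over the words with $\deg\rho_i=r_i$. Thus the normalized cuspidal
components of a form $f$ on a Levi subgroup $\Lt$ break up into pieces $f_y$
indexed by words. We let $\EE(f)$ be the finite set of words $y$ with $f_y\neq0$.
The map $f\mapsto f_y$ is equivariant, so all the non-zero forms in an
irreducible representation $\pi$ have the same set $\EE(\pi)$. By (E1) and
Proposition \ref{P:weyl}, the words in $\EE(\pi)$ are rearrangements of one
multiset, which we call the \emph{letters of $\pi$}.

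The same definitions apply to the direct product $L'$ of the blocks of $\Lt$, and
\begin{equation}\label{E:words}
\EE(\Theta\varphi)=\EE(\varphi).
\end{equation}
Indeed, $\Theta$ commutes with constant terms and preserves inner products. For
$M\subseteq L$, a theta factor of $L$ times theta factors for the parts of $M$ in
the blocks of $L$ is a theta factor of $M$. Finally, the functions $u_h$ in
\eqref{E:translate} preserve each space $W(\rho_1,\dots,\rho_k)$.

By an \emph{eigenform} we mean a non-zero form on some $\GLt_r$ on which
$A_{\GL_r}$ acts by a character. All its words have the same center. We call it
\emph{essentially square-integrable} if its twist by some power of $\nu$ lies in
$\AF_2$. By (E1), this holds for an eigenform $f$ if and only if
\begin{equation}\label{E:criterion}
e(x)<e(y)\quad\text{for all $y\in\EE(f)$ and all proper non-empty prefixes $x$
of $y$}.
\end{equation}
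The words of such forms will be called \emph{discrete}. Up to a twist, they are
the words of discrete representations.

\begin{Lem}\label{L:subword}
Let $f\in\AF(\Lt)$ and $xyz\in\EE(f)$, where $y$ is a non-empty word lying in one
block of $L$. Then there is an eigenform $f'$ on $\GLt_{\deg y}$ such that
$y\in\EE(f')$, and $xy'z\in\EE(f)$ for all $y'\in\EE(f')$.
\end{Lem}

\begin{proof}
Cut the blocks of $L$ at the two ends of $y$. Take the normalized constant term of
a suitable $K$-translate of $f$ along the resulting parabolic subgroup, and
restrict it to the Levi subgroup. This keeps the word $xyz$ and creates no new
word. By \eqref{E:words} we obtain a tensor
$\varphi\in\AF'\otimes\AF(\GLt_{\deg y})\otimes\AF''$ with
$xyz\in\EE(\varphi)\subseteq\EE(f)$. Here $\AF'$ and $\AF''$ are the spaces of
forms on the products of the blocks before and after $y$.

Choose linear forms on $\AF'$ and $\AF''$ which factor through the $x$-piece and
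the $z$-piece, and whose tensor product does not kill $\varphi_{xyz}$.
Contracting $\varphi$ with them gives a form $f''$ with the two required
properties. Write $f''$ as a finite sum $\sum_{l,s}(\log\nu)^l\nu^sf_{l,s}$, where
the forms $f_{l,s}$ are invariant under $A_{\GL_{\deg y}}$. Then $\EE(f'')$ is the
union of the sets $\EE(\nu^sf_{l,s})$, and we take for $f'$ one of the
$\nu^sf_{l,s}$.
\end{proof}

\begin{Lem}\label{L:standard}
Every eigenform $f$ has a word $\Delta_1\cdots\Delta_l$ in which the $\Delta_i$
are discrete words and $e(\Delta_1)\geq\cdots\geq e(\Delta_l)$. It can be chosen
with $l\geq2$ unless $f$ is essentially square-integrable.
\end{Lem}

\begin{proof}
To a word $y\in\EE(f)$ attach the points $(\deg x,e(x)\deg x)$ of the plane,
where $x$ runs over its prefixes, together with their least concave majorant. The
two end points do not depend on $y$. Choose $y$ so that the integral of the
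majorant is maximal and, subject to this, so that as many points as possible lie
on the majorant. Cut $y$ at those points. This gives $y=\Delta_1\cdots\Delta_l$.
The $e(\Delta_i)$ are the successive slopes of the majorant, so they are
non-increasing.

Apply Lemma \ref{L:subword} to $\Delta_i$. If the resulting form violated
\eqref{E:criterion}, we could replace $\Delta_i$ so as to get a word of $f$ which
has all the cutting points and one more point on or above the majorant. This
contradicts the choice of $y$. So $\Delta_i$ is discrete. If $l=1$, the majorant
is the chord, and by the choice of $y$ no word of $f$ has an interior point on or
above it. This is \eqref{E:criterion} for $f$.
\end{proof}

\begin{Lem}\label{L:symmetry}
The multiset of letters of a discrete word $y$ is stable under the reflection
$\tau\nu^e\mapsto\tau\nu^{2e(y)-e}$.
\end{Lem}

\begin{proof}
After a twist, $y$ is a word of a form $\psi$ in a normalized discrete
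representation. The cuspidal support of $\psi$ lies in one Weyl orbit $O$. By
Proposition \ref{P:weyl}, it suffices to show that $O^*=O$.

If not, there is an $h$ as in (E4) which is $1$ on $O$ and $0$ on $O^*$. One
obtains it by interpolating with polynomials times $e^{(\lambda,\lambda)}$, for an
invariant positive definite form $(\lambda,\lambda)$, and averaging over the Weyl
group. Both $h$ and $1-h^*$ vanish on $O^*$. So for large $\ell$, the form $\psi$
is orthogonal to all $\PE_{h^\ell\Phi}$ and all $\PE_{(1-h^*)^\ell\Phi}$. This
means that
\[
(\Op(h)^*)^\ell\psi=0\quad\text{and}\quad(1-\Op(h))^\ell\psi=0 .
\]
Since $\Op(h)$ is normal, the first equation gives $\Op(h)\psi=0$. The second then
gives $\psi=0$, a contradiction.
\end{proof}

\subsection{\bf The discrete words}

\begin{Lem}\label{L:ends}
The letters of a discrete representation $\pi$ of $\GLt_r$ lie on one line. The
largest exponent occurs only once, and every word of $\pi$ ends with it. The
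smallest exponent occurs only once, and every word of $\pi$ begins with it.
\end{Lem}

\begin{proof}
We may assume that $\pi$ is not cuspidal. Let $y\rho\in\EE(\pi)$, where $\rho$ is
a letter. By Lemmas \ref{L:subword} and \ref{L:standard}, $\pi$ has a word
$\Delta_1\cdots\Delta_l\rho$ with discrete $\Delta_i$ of non-increasing centers.
By \eqref{E:criterion}, $e(\Delta_i)\leq e(\Delta_1)<0$.

Let $\tau\nu^e$ be a letter of $\Delta_i$. Apply Lemma \ref{L:symmetry} first to
$\Delta_i$ and then to $\pi$. It shows that $\tau\nu^{e-2e(\Delta_i)}$ is a letter
of $\pi$, and this letter has a larger exponent. So no letter of $y$ is maximal
among the letters of $\pi$ on its line. Hence the only line is that of $\rho$, and
$\rho$ is strictly larger than all the other letters.

For the first letter, use in the same way a word $\rho\Delta_1\cdots\Delta_l$.
Here \eqref{E:criterion} gives $e(\Delta_i)\geq e(\Delta_l)>0$.
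\end{proof}

Fix a unitary letter $\tau$ of degree $m$, and put $\sigma=\sigma(\tau)$. Let $B$
be the set of $\beta>0$ for which $(\tau\nu^{-\beta/2})(\tau\nu^{\beta/2})$ is
discrete. It is bounded, by the bound on unitary Satake parameters.

\begin{Lem}\label{L:rankone}
Let $\Sigma=(\tau\ot\cdots\ot\tau)_\omega$. If the operator on
$I(\Sigma\nu^\lambda)$ which interchanges the blocks $i$ and $i+1$ has a pole at
$\lambda_i-\lambda_{i+1}=\beta>0$, then $\beta\in B$.
\end{Lem}

\begin{proof}
The operator is induced from the Levi subgroup $L$ in which these two blocks are
merged. By \eqref{E:constant}, some Eisenstein series on $\Lt$ has a pole there.
The term $w=1$ is holomorphic, so the leading coefficient has only one word. The
letters of this word in positions $i$ and $i+1$ are $\tau\nu^{\lambda_{i+1}}$ and
$\tau\nu^{\lambda_i}$, and we may take $\lambda$ real. Lemma \ref{L:subword} gives
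an eigenform on $\GLt_{2m}$ whose only word consists of these two letters. It
satisfies \eqref{E:criterion}.
\end{proof}

The key step is that a discrete word can be lengthened by one letter. The symmetry
of both the old word and the new one then leaves only one possibility.

\begin{Lem}\label{L:extension}
Let $\pi$ be a discrete representation with letters
$\tau\nu^{e_1},\dots,\tau\nu^{e_a}$, where $e_1\leq\cdots\leq e_a$. Assume that
$\sigma+e_a-e_i\notin B$ for all $i<a$. Then the word
$y\,(\tau\nu^{e_a+\sigma})$ is discrete for some $y\in\EE(\pi)$, and
$e_{i+1}-e_i=\sigma$ for all $i<a$.
\end{Lem}

\begin{proof}
Let $\Pi=(\tau\ot\pi)_\omega$, $\lambda=(s,0)$ and $s_0=e_a+\sigma$. We have
\begin{equation}\label{E:product}
C^S(s,\tau,\pi)=\prod_{i=1}^aC^S(s-e_i,\tau,\tau),
\end{equation}
and this has a pole at $s_0$ by Lemma \ref{L:landau}. By Lemma \ref{L:pole}, so
does $J(s)\phi$ for some $\phi\in I(\Pi)$.

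Let $P$ be of type $(m,\dots,m)$. By \eqref{E:constant}, the only cuspidal
component of $E(\phi,\lambda)$ is $\sum_{l=0}^aJ(w_l)(\phi_\lambda)_P$, where $w_l$
moves the first block past the next $l$ blocks. The words of $\phi_\lambda$ are
$(\tau\nu^s)\,y$ with $y\in\EE(\pi)$, and every such $y$ ends with
$\tau\nu^{e_a}$. So for $l<a$, the operator $J(w_l)$ acts on each piece by a
product of rank one operators with parameters $s-e_i$, where $i<a$. (If the piece
has logarithmic factors, derivatives of such a product appear.) By Lemma
\ref{L:rankone} and the assumption, these terms are holomorphic at $s_0$.

The term $l=a$ is $(J(s)\phi)_P$. It has a pole at $s_0$, because the constant term
along $P$ is injective on $I({}^{w_a}\Pi)$. Hence $E(\phi,\lambda)$ has a pole at
$s_0$, and its leading coefficient is an eigenform all of whose words have the
form $y\,(\tau\nu^{s_0})$ with $y\in\EE(\pi)$. Their proper prefixes have center at
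most $0$, while their own center is positive. So they are discrete by
\eqref{E:criterion}.

By Lemma \ref{L:symmetry}, the multiset $Y=\{e_1,\dots,e_a\}$ is symmetric about
$0$. Likewise $Y\cup\{e_a+\sigma\}$ is symmetric, necessarily about the midpoint
$\sigma/2$ of its extreme elements. Therefore
\[
Y\cup\{e_a+\sigma\}=(\sigma-Y)\cup\{-e_a\}=\{e_1\}\cup(Y+\sigma).
\]
Listing both sides in increasing order gives $e_{i+1}=e_i+\sigma$.
\end{proof}

\begin{Prop}\label{P:segments}
We have $B=\{\sigma\}$, and the discrete words are exactly the segments.
\end{Prop}

\begin{proof}
Suppose that $\beta\in B$ and $\beta\neq\sigma$. Since $B$ is bounded, we may add a
non-negative multiple of $\sigma$ to $\beta$ and assume also that
$\beta+\sigma\notin B$. Lemma \ref{L:extension} with $a=2$ then gives
$\beta=\sigma$, a contradiction. So $B\subseteq\{\sigma\}$.

By Lemma \ref{L:ends}, the assumption of Lemma \ref{L:extension} now holds for
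every discrete representation $\pi$. So the letters of $\pi$ are those of a
segment. We show by induction on the length that each word $y\rho$ of $\pi$ is
itself a segment, where $\rho$ is the last letter and $y$ is non-empty.

Let $f'$ be attached to $y$ by Lemma \ref{L:subword}, and let
$\Delta_1\cdots\Delta_l$ be the word of $f'$ given by Lemma \ref{L:standard}. Then
$\Delta_1\cdots\Delta_l\rho\in\EE(\pi)$. By induction the $\Delta_i$ are segments,
and they are disjoint pieces of one segment. By Lemma \ref{L:ends}, $\Delta_1$
contains the smallest letter. So $e(\Delta_1)<e(\Delta_i)$ for all $i>1$, which
forces $l=1$. Hence $f'$ is essentially square-integrable, and $y$ is a segment by
induction. As $\rho$ is the largest letter, $y\rho$ is a segment.

Conversely, a single letter is discrete, and Lemma \ref{L:extension} shows
inductively that every segment is discrete. In particular $\sigma\in B$.
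\end{proof}

\subsection{\bf Irreducibility of the space of residues}

It remains to show that a segment and a central character belong to only one
discrete representation. Let $\tau$ be normalized, let $P=MU$ be of type
$(m,\dots,m)$, and let $\Sigma=(\tau\ot\cdots\ot\tau)_\omega$. By Proposition
\ref{P:weyl}, $\Sigma$ is stable under all permutations of the blocks.

Let $L\supseteq M$ be a Levi subgroup. Consider the $\lambda$ whose coordinates
have sum zero on each block of $L$. On this space we have the coordinates
$z_i=\lambda_i-\lambda_{i+1}$, for $i$ and $i+1$ in the same block of $L$. Let
$\lambda^L$ be the point where all $z_i=\sigma$, and let $w_L$ be the permutation
which reverses the order in each block of $L$. So $w_L\lambda^L=-\lambda^L$. Let
$\UU^L$ be the space of forms on $\Lt$ which are invariant under $A_L$, transform
under $Z$ by $\omega$, and have no word other than that of
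$\Sigma\nu^{-\lambda^L}$. By (E1), $\UU^L\subseteq\AF_2(\Lt)$.

By (E3), Lemma \ref{L:rankone} and Proposition \ref{P:segments}, a rank one
operator has no singularity in the right half plane except a simple pole at
$\sigma$. So in the region where all $\Re z_i>\sigma/2$, the operator
$J(w,\lambda)$ has at most simple poles, along those hyperplanes $z_i=\sigma$ for
which $w$ inverts $i$ and $i+1$. Only $w_L$ inverts all these pairs. Hence for
$f\in I^L(\Sigma)$ we may define
\[
E^Lf=\lim_{\lambda\to\lambda^L}\prod_i(z_i-\sigma)E(f,\lambda),\qquad
J^Lf=\lim_{\lambda\to\lambda^L}\prod_i(z_i-\sigma)J(w_L,\lambda)f .
\]
By (E2), we have $E^Lf\in\UU^L$ and $(E^Lf)_P=J^Lf$. Here and below the constant
term is taken along $P\cap L$.

\begin{Lem}\label{L:residue}
The map $E^L:I^L(\Sigma)\to\UU^L$ is surjective, and there is a constant
$\kappa_L>0$ such that
\[
\kappa_L\la\psi,E^Lf\ra=\la\psi_P,f\ra\qquad
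(\psi\in\UU^L,\ f\in I^L(\Sigma)).
\]
\end{Lem}

\begin{proof}
Let $\HH$ be the closed span of the $\PE_\Phi$ attached to the component of
$\Sigma$. By (E4) it contains $\UU^L$. Put
$h(\lambda)=\exp(\sum_i\lambda_i^2-\|\lambda^L\|^2)$. Then
$\Op(h)=\Op(h^{1/2})^2$ is a positive operator on $\HH$.

Write $\la\Op(h)^\ell\PE_\Phi,\PE_{\Phi'}\ra$ as in \eqref{E:inner}, and move each
contour in turn to $\Re z_i=3\sigma/4$. This is allowed by (E3). We obtain a sum of
integrals of residues, in each of which every $z_i$ either equals $\sigma$ or has
real part $3\sigma/4$. The fundamental weights have non-negative inner products, so
$\|\Re\lambda\|$ is strictly increasing in each $\Re z_i>0$. Hence $|h|$ is bounded
by a constant less than $1$ on every contour except the point $\lambda^L$, where
$h=1$. Therefore
\begin{align*}
\lim_{\ell\to\infty}\la\Op(h)^\ell\PE_\Phi,\PE_{\Phi'}\ra
&=\kappa_L\la J^L\Phi(\lambda^L),\Phi'(\lambda^L)\ra\\
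&=\kappa_L\la E^L\Phi(\lambda^L),\PE_{\Phi'}\ra ,
\end{align*}
where $\kappa_L>0$ depends only on the measures. Since the limit exists, the
spectral theorem shows that it equals $\la p\PE_\Phi,\PE_{\Phi'}\ra$, where $p$ is
the projection onto the fixed vectors of $\Op(h)$. Thus
\[
p\PE_\Phi=\kappa_LE^L\Phi(\lambda^L).
\]

Let $\psi\in\UU^L$. Since $h(\lambda^L)=1$, (E4) shows that a power of $\Op(h)-1$
kills $\psi$. So $p\psi=\psi$, and
\[
\la\psi,\PE_\Phi\ra=\kappa_L\la\psi,E^L\Phi(\lambda^L)\ra .
\]
If $\psi$ is orthogonal to the image of $E^L$, it is therefore orthogonal to $\HH$,
and hence zero. As $\UU^L$ is admissible and unitary, $E^L$ is surjective. In
particular $\psi_P$ has no logarithmic factors, so the left side of the last
formula is $\la\psi_P,\Phi(\lambda^L)\ra$. Finally, $\Phi(\lambda^L)$ is arbitrary.
\end{proof}

When $L$ is the full group $\GL_{am}$, we write $\Speh(\tau,a)_\omega$ for $\UU^L$.
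For a unitary $\tau$ which is not normalized we define it by twisting.

\begin{Thm}\label{T:speh}
Each $\Speh(\tau,a)_\omega$ is irreducible, and it is the full space of residues
of the Eisenstein series induced from $(\tau\ot\cdots\ot\tau)_\omega\nu^\lambda$ at
$\lambda=\sigma(\tau)(\frac{a-1}2,\dots,\frac{1-a}2)$. Every discrete
representation of $\GLt_r$ equals $\Speh(\tau,a)_\omega$ for a unique unitary
letter $\tau$, a unique $a$ and a unique compatible $\omega$.
\end{Thm}

\begin{proof}
We may assume that everything is normalized. The space is non-zero by Proposition
\ref{P:segments} and Lemma \ref{L:twist}(b), and it is the space of residues by
Lemma \ref{L:residue}. By Proposition \ref{P:segments}, every discrete
representation lies in exactly one such space. So only the irreducibility has to
be proved.

Suppose that $\Speh(\tau,a)_\omega$ contains two orthogonal irreducible
representations $\pi$ and $\pi'$. We work in $G=\GL_{2am}$, with
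$L=\GL_{am}\times\GL_{am}$. Let $\Pi=(\pi\ot\pi')_{\omega'}$ for a compatible
$\omega'$, and let $w$ interchange the two blocks of $L$. Define $\Sigma$, $\UU^L$
and $\UU^G$ by means of $2a$ copies of $\tau$ and the character $\omega'$. Both $\Pi$
and ${}^w\Pi$ lie in $\UU^L$ by \eqref{E:words}. They are orthogonal by
\eqref{E:perp} and Proposition \ref{P:weyl}.

Let $e_1,\dots,e_a$ be the exponents of the segment. By Lemma \ref{L:landau},
\[
C^S(s,\pi,\pi')=\prod_{i,l}C^S(s+e_i-e_l,\tau,\tau)
\]
has a pole at $s=a\sigma$, because one argument is then $\sigma$ and the others are
larger. By Lemma \ref{L:pole}, there is $\phi\in I(\Pi)$ such that $J(s)\phi$ has a
pole at $a\sigma$. Inducing the surjection of Lemma \ref{L:residue} from $L$ to
$G$, we write $\phi=E^Lf$ with $f\in I(\Sigma)$.

We have $J(w_G,\lambda)=J(w,w_L\lambda)J(w_L,\lambda)$. Compute $J^Gf$ by first
taking the residues inside $L$. This leaves the line
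$\lambda=\lambda^L+(\frac s2,\dots,\frac s2,-\frac s2,\dots,-\frac s2)$, on which
$z_a-\sigma=s-a\sigma$. Since $J^Lf=\phi_P$, we get
\[
J^Gf=\lim_{s\to a\sigma}(s-a\sigma)\,(J(s)\phi)_P .
\]
The constant term along $P$ is injective on $I(\UU^L)$. So the pole of $J(s)\phi$
is simple, and its residue $\phi'$ satisfies
\[
(E^Gf)_P=J^Gf=\phi'_P\neq0 .
\]
By \eqref{E:space}, $\phi'$ lies in $I({}^w\Pi)$, so it is orthogonal to $\phi$.
Now apply Lemma \ref{L:residue} for $G$, and then for $L$ followed by integration
over $K$. This gives
\[
\kappa_G\|E^Gf\|^2=\la\phi'_P,f\ra=\kappa_L\la\phi',E^Lf\ra
=\kappa_L\la\phi',\phi\ra=0 ,
\]
which is a contradiction.
\end{proof}

\subsection{\bf Proof of the Main Theorem}

We first extend Theorem \ref{T:cuspidal} to the discrete spectrum.

\begin{Thm}\label{T:rigid}
Let $\pi$ and $\pi'$ be discrete representations of $\GLt_r$ with
$t_v(\pi)=t_v(\pi')$ for almost all $v$. Then $\pi'=\chi\pi$ for some $\chi\in X$.
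If the central characters agree, then $\pi'=\pi$.
\end{Thm}

\begin{proof}
As before, we may assume that both are normalized. Write
$\pi=\Speh(\tau,a)_\omega$ and $\pi'=\Speh(\tau',a')_{\omega'}$, with increasing
exponents $e_i$ and $e'_i$. By symmetry we may assume $e_a\geq e'_{a'}$. For large
$S$, \eqref{E:product} and its analogue for $\pi'$ give
\[
\prod_{i=1}^aC^S(s-e_i,\tau,\tau)=\prod_{i=1}^{a'}C^S(s-e'_i,\tau,\tau').
\]
The left side has a pole at $s=e_a+\sigma(\tau)$, where all the arguments on the
right are positive. So $C^S(s,\tau,\tau')$ has a pole in $\Re s>0$.

By Proposition \ref{P:holomorphic}, $\tau'$ has the same degree as $\tau$ and is not
orthogonal to $X\tau$. It is therefore equivalent to a twist of $\tau$, and by
Theorem \ref{T:cuspidal} it defines the same letter. Then $a=a'$, and we conclude
by Theorem \ref{T:speh} and Lemma \ref{L:twist}(b).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
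Part (a) is Theorem \ref{T:mtp}.

By Theorem \ref{T:rigid}, $\AF_2(\GLt_{r_i})$ is multiplicity free. So it is the
direct sum of the spaces $X\pi_i$, where $\pi_i$ runs over the discrete
representations modulo $X$. By Proposition \ref{P:theta},
\[
\AF_2(\Mt)=\Theta\Big(\bigotimes_i\AF_2(\GLt_{r_i})\Big)
=\bigoplus_{\pi_1,\dots,\pi_k}W(\pi_1,\dots,\pi_k).
\]
Together with Theorem \ref{T:mtp}, this proves (b).

Suppose that two summands $(\pi_1\ot\cdots\ot\pi_k)_\omega$ and
$(\pi'_1\ot\cdots\ot\pi'_k)_{\omega'}$ are equivalent at almost all places. Then
the Hecke character $a\mapsto(\omega/\omega')(a^{n/d}I_r)$ is trivial at almost all
places, so $\omega=\omega'$. By Section \ref{S:satake}, $t_v(\pi_i)=t_v(\pi'_i)$ for
all $i$ and almost all $v$. So $X\pi_i=X\pi'_i$ by Theorem \ref{T:rigid}, and the two
summands coincide. In particular the summands in (b) are pairwise inequivalent, so
they are the only irreducible subrepresentations of $\AF_2(\Mt)$. This proves (c).
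\end{proof}

\end{document}
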